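\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkb}{\mathfrak{b}}
\newcommand{\fkc}{\mathfrak{c}}
\newcommand{\fkd}{\mathfrak{d}}
\newcommand{\fkD}{\mathfrak{D}}
\newcommand{\fke}{\mathfrak{e}}
\newcommand{\fkf}{\mathfrak{f}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkq}{\mathfrak{q}}
\newcommand{\fkX}{\mathfrak{X}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\vphi}{\varphi}
\newcommand{\ov}[1]{{\overline{#1}}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
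\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\Av}{Av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Growth numbers over the CM field]{Mazur's growth number
conjecture over the field of complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R23, 11G05, 11G40, 11F67}
\keywords{Iwasawa theory, growth numbers, CM elliptic curves, Hecke
characters, nonvanishing of $L$-values}

\begin{abstract}
We consider the Hecke characters of an imaginary quadratic field $K$
that have a given odd weight and are unramified outside a given finite
set of primes. We prove that, apart from the self-dual ones, only
finitely many have vanishing central $L$-value. It follows that an
elliptic curve over $\bbQ$ with CM by $K$ has finitely generated
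Mordell--Weil group over every $\bbZ_p$-extension of $K$ other than
the anticyclotomic one, for every prime $p$. The main ingredient is a
bound for the number of small integers in a level set of a character,
uniform in the direction of the character.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $E/\bbQ$ be an elliptic curve and $K$ an imaginary quadratic
field. Mazur's growth number conjecture \cite[\S18]{M2} predicts, for
a good ordinary prime $p$, that the Selmer corank of $E$ is bounded in
each of the uncountably many $\bbZ_p$-extensions of $K$, with the
possible exception of the anticyclotomic one. When $E$ has CM by $K$,
the work of Coates--Wiles \cite{CW} and Rubin \cite{Ru} reduces this
to the nonvanishing of central values of Hecke $L$-functions. The
anticyclotomic twists were treated by Greenberg \cite{G1} and Rohrlich
\cite{R1}, and the cyclotomic twists by Rohrlich \cite{R2,R3}. Further
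families of Hecke characters are studied in \cite{G2,G3,R3}, and we
claim no novelty for the special cases of our theorem found there. We
know of no earlier result that covers all twists.

The present paper proves nonvanishing for all but finitely many of the
twists that are unramified outside a finite set $P$ and are not
anticyclotomic. The set $P$ is arbitrary: it may contain split, inert
and ramified primes, primes of bad reduction, and $2$. Together with
\cite{R1}, this determines the rank of $E$, up to a bounded error, in
every finite abelian extension of $K$ unramified outside $P$. In
particular it proves Mazur's prediction when $K$ is the CM field, with
no hypothesis on $p$. We prove nothing about curves that do not have
CM by $K$.

As in \cite{R1,R2}, we average an approximate functional equation over
Galois conjugates, and use cancellation among root numbers to
unbalance it. The terms that survive lie on a $p$-adic curve of the
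shape $a\log\alpha+b\log\ov\alpha\equiv0$. Its slope is an arbitrary
$p$-adic number, so results on approximation of algebraic numbers do
not apply. We instead use its curvature, by a $p$-adic version of
Jarn\'\i k's argument \cite{J}, in the spirit of the determinant
method of \cite{BP,HB}. Near the anticyclotomic direction both the
curvature and the cancellation disappear. There we use twisted
averages, a device familiar from \cite{LR}, to show that vanishing
forces the character to be self-dual.

The arithmetic applications come first, in \S\ref{S:curves}. The
nonvanishing theorem is stated and proved in \S\ref{S:hecke}, which
does not depend on \S\ref{S:curves} and allows any imaginary quadratic
field and any odd weight.

\section{CM elliptic curves in abelian towers}\label{S:curves}

\subsection{Notations and hypotheses}

We fix an elliptic curve $E/\bbQ$ with CM by an order of $K$, and
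embeddings of $\ov\bbQ$ into $\bbC$ and into each $\ov\bbQ_p$. We
write $\vphi_E$ for the unitary Hecke character of $K$ with
$L(E/\bbQ,s)=L(s-\frac12,\vphi_E)$. In the terminology of
\S\ref{S:setup} it has weight $1$ and is self-dual.

Let $P$ be a finite set of primes containing those of bad reduction,
and let $K_P$ be the maximal abelian extension of $K$ unramified
outside $P$. The letter $\chi$ ranges over the characters of finite
order of $\Gal(K_P/K)$, viewed as characters of ideals. Put
$\chi^c(\fka)=\chi(\ov\fka)$. We call $\chi$ \emph{anticyclotomic} if
$\chi^c=\chi^{-1}$, which is to say that $\vphi_E\chi$ is self-dual.
Put $w(\chi)=1$ if $\chi$ is anticyclotomic and $\vphi_E\chi$ has root
number $-1$, and $w(\chi)=0$ otherwise. For a finite extension $F/K$
inside $K_P$, let $w(F)$ be the sum of the $w(\chi)$ over the
characters of $\Gal(F/K)$.

\subsection{Ranks and central values}

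Let $g_\chi$ be the newform of weight $2$ attached to $\vphi_E\chi$,
and $A_\chi/\bbQ$ its abelian variety. Put
$r(\chi)=\rank A_\chi(\bbQ)/\dim A_\chi$. Let $s_p(\chi)$ be the
dimension of the Bloch--Kato Selmer group of the two-dimensional
summand of $V_pA_\chi\otimes\ov\bbQ_p$ belonging to $g_\chi$.

The Tate module of $\Res_{F/\bbQ}E$, tensored with $\ov\bbQ_p$, is the
sum of the summands belonging to $g_\chi$ and $g_{\chi^c}$, as $\chi$
runs over the characters of $\Gal(F/K)$. Using Faltings's isogeny
theorem for the first identity, one obtains
\begin{equation}\label{E:decomp}
\rank E(F)=\sum_\chi\bigl(r(\chi)+r(\chi^c)\bigr),\qquad
\corank\Sel_{p^\infty}(E/F)=\sum_\chi\bigl(s_p(\chi)+s_p(\chi^c)\bigr).
\end{equation}
We use the following known results.
\begin{itemize}
\item[(a)] If $L(\frac12,\vphi_E\chi)\neq0$, then
$r(\chi)=s_p(\chi)=0$ for all $p$. See \cite[Theorem~14.2]{K}, which
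for CM forms rests on \cite{Ru}.
\item[(b)] If $\chi$ is anticyclotomic, so that $g_\chi$ has trivial
character, and $L(s,\vphi_E\chi)$ has a simple zero at $\frac12$, then
$r(\chi)=s_p(\chi)=1$ for all $p$ \cite{GZ,KL}.
\item[(c)] For all but finitely many anticyclotomic $\chi$, the order
of $L(s,\vphi_E\chi)$ at $\frac12$ is $w(\chi)$ \cite{R1}.
\end{itemize}

\begin{theorem}\label{T:rank}
Let $p$ be any prime. As $F$ ranges over the finite extensions of $K$
inside $K_P$, the integers
\[
\rank E(F)-2w(F)\qquad\text{and}\qquad
\corank\Sel_{p^\infty}(E/F)-2w(F)
\]
are bounded. They are constant once $F$ contains a certain finite
extension of $K$, which depends only on $E$ and $P$.
\end{theorem}

\begin{proof}
One has $r(\chi)=s_p(\chi)=w(\chi)$ for all $\chi$ outside a finite
set independent of $p$. For anticyclotomic $\chi$ this follows from
(a), (b) and (c). For the others it follows from (a) and
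Theorem~\ref{T:main} below. On the anticyclotomic characters of
$\Gal(F/K)$ the map $\chi\mapsto\chi^c$ is inversion, so
$\sum_\chi w(\chi^c)=w(F)$. Now apply \eqref{E:decomp}.
\end{proof}

\subsection{The growth number conjecture}

\begin{theorem}\label{T:mazur}
Let $p$ be any prime, and let $K_\infty=\bigcup_iK_i$ be any
$\bbZ_p$-extension of $K$ other than the anticyclotomic one.
\begin{enumerate}
\item The corank of $\Sel_{p^\infty}(E/K_i)$ is equal to a constant
$s$ for $i\gg0$, and $E(K_\infty)$ is finitely generated.
\item If $E$ has good ordinary reduction at $p$, then the Pontryagin
dual of $\Sel_{p^\infty}(E/K_\infty)$ is torsion over
$\bbZ_p[\![\Gal(K_\infty/K)]\!]$. If $\mu,\la$ are its Iwasawa
invariants, then the quotient of $\Sha(E/K_i)[p^\infty]$ by its
maximal divisible subgroup has order $p^{\mu p^i+(\la-s)i+O(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $P$ to contain $p$. If infinitely many characters of
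$\Gal(K_\infty/K)$ were anticyclotomic, then $K_\infty/\bbQ$ would be
Galois with complex conjugation acting by $-1$, which we have
excluded. Thus $w(K_i)$ is bounded. By Theorem~\ref{T:rank} the ranks
and coranks are bounded, and being nondecreasing they stabilize.

We next check that $E(K_\infty)$ has finite torsion. After an isogeny,
$E$ has CM by the maximal order. The field $K(E[\fkm])$ contains the
ray class field modulo $\fkm$, and $K_\infty/K$ is unramified outside
$p$, so the prime-to-$p$ torsion is finite. Suppose that
$K(E[\fkp^\infty])\subseteq K_\infty$ for some $\fkp\mid p$. Then $p$
splits in $K$, since otherwise this extension has $\bbZ_p$-rank $2$.
Moreover $\vphi_E$ is unramified outside $p$. But the restriction of
$\vphi_E$ to the ideles of $\bbQ$ is the quadratic character of $K$,
so $\vphi_E$ is ramified at the primes that ramify in $K$. This is a
contradiction.

Let $t$ be the order of the torsion subgroup, and choose $i$ with
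$\rank E(K_i)$ maximal. Any $Q\in E(K_\infty)$ has a nonzero multiple
in $E(K_i)$, so $\sigma Q-Q$ is torsion for all
$\sigma\in\Gal(K_\infty/K_i)$. Hence $tE(K_\infty)\subseteq E(K_i)$,
which proves (1).

For (2), let $X$ be the dual in question. Mazur's control theorem
(\cite{M1}, \cite[Theorem~1.2]{G4}) says that the map from the
coinvariants $X_{\Gal(K_\infty/K_i)}$ to the dual of
$\Sel_{p^\infty}(E/K_i)$ has finite kernel and cokernel of bounded
order. So the coinvariants have rank $s$ for $i\gg0$, and $X$ is
torsion. For such a module the torsion subgroup of the coinvariants
has order $p^{\mu p^i+(\la-s)i+O(1)}$, by \cite[Lemma~8.1]{HP}.
Finally, the Selmer group and $\Sha(E/K_i)[p^\infty]$ have the same
quotient by their maximal divisible subgroups.
\end{proof}

\section{Central values of Hecke characters of imaginary quadratic
fields}\label{S:hecke}

\subsection{Notations and statement}\label{S:setup}

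In this section $K\subset\bbC$ is any imaginary quadratic field, with
ring of integers $\calO$, discriminant $D$ and quadratic character
$\eta$. We fix an odd integer $\ell\geq1$ and a finite set of primes
$P$. Enlarging $P$, we assume that it contains the prime divisors of
$2D$. Write $\calO_p=\calO\otimes\bbZ_p$ and
$U=\prod_{p\in P}\calO_p^\times$. For a positive integer $a$, we write
$a_p$ for the largest power of $p$ dividing it.

Let $\fkX$ be the set of unitary Hecke characters $\vphi$ of $K$ that
are unramified outside $P$ and have \emph{weight} $\ell$. This means
that
\[
\vphi((\alpha))=\vphi_f(\alpha)\,(\alpha/|\alpha|)^\ell
\qquad\text{for $\alpha\in\calO$ prime to $P$},
\]
where $\vphi_f$ is a character of finite order of $U$. We take $\vphi$
primitive, of conductor $\fkf$, and extend it by zero to the ideals
not prime to $\fkf$.

The restriction of $\vphi_f$ to $\prod_{p\in P}\bbZ_p^\times$ is a
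Dirichlet character $\ep$, whose conductor we call $q$. Taking
$\alpha=-1$ shows that $\ep$ is odd. For $\fka$ prime to $P$ one has
\begin{equation}\label{E:norm}
\vphi(\fka)\vphi(\ov\fka)=\ep(\Nm\fka).
\end{equation}
We call $\vphi$ \emph{self-dual} if
$\vphi(\ov\fka)=\ov{\vphi(\fka)}$ for all $\fka$. By \eqref{E:norm}
this is equivalent to $\ep=\eta$.

\begin{theorem}\label{T:main}
There are only finitely many $\vphi\in\fkX$ that are not self-dual and
satisfy $L(\frac12,\vphi)=0$.
\end{theorem}

The proof occupies the rest of the paper. Implied constants depend
only on $K$, $P$, $\ell$ and choices fixed in terms of these, unless a
subscript indicates otherwise.

Put $A=\sqrt{|D|\Nm\fkf}/2\pi$, and let $W(\vphi)$ be the root number.
The completed $L$-function is $A^s\Gamma(s+\frac\ell2)L(s,\vphi)$. Its
functional equation gives, for every $X>0$, the identity
\begin{equation}\label{E:afe}
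L(\tfrac12,\vphi)=
\sum_\fka\frac{\vphi(\fka)}{\sqrt{\Nm\fka}}
 V\Bigl(\frac{\Nm\fka}X\Bigr)
+W(\vphi)\sum_\fka\frac{\ov{\vphi(\fka)}}{\sqrt{\Nm\fka}}
 V\Bigl(\frac{X\Nm\fka}{A^2}\Bigr)
\end{equation}
(see \cite[\S5.2]{IK}). Here, with $\kappa=(\ell+1)/2$,
\[
V(y)=\frac1{\Gamma(\kappa)}\int_y^\infty e^{-t}t^{\kappa-1}\,dt
=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(s+\kappa)}{\Gamma(\kappa)}
 y^{-s}\,\frac{ds}s.
\]
Thus $0\leq V\leq1$, $V(y)=1+O(y)$ and $V(y)\ll e^{-y/2}$.

\subsection{Galois conjugates and their root numbers}

We may assume that $\fkX$ is nonempty, and fix $\vphi_0\in\fkX$. Each
$\vphi\in\fkX$ is $\vphi_0\chi$ for a character $\chi$ of finite order
of the Galois group $G$ of the maximal abelian extension of $K$
unramified outside $P$. By class field theory, $G$ is the product of a
finite group and $\prod_{p\in P}\bbZ_p^2$. Let $F_0$ be the number
field generated over $K$ by the values of $\vphi_0\Nm^{\ell/2}$. We
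fix a positive integer $M$ such that
\begin{itemize}
\item $p^2\mid M$ for all $p\in P$,
\item $M$ kills $(\vphi_0)_f$ and the torsion subgroups of $G$ and
$U$, and
\item $\bbQ(\mu_M)$ contains $F_0\cap\bbQ^{\mathrm{ab}}$ and $\sqrt p$
for all $p\in P$.
\end{itemize}
Put $\theta=\chi^M$. Then $\theta((\alpha))=\theta_f(\alpha)$ for
$\alpha$ prime to $P$, where $\theta_f=\vphi_f^M$. The restriction of
$\theta_f$ to $\calO_p^\times$ has $p$-power order. The $p$-primary
part of $\theta$ factors through a $\bbZ_p$-extension, and so is
unramified outside $p$.

Let $j\geq0$ and $k=1+Mj$. There is an automorphism $\sigma_k$ of
$\bbC$ that fixes $F_0$ and raises to the $k$th power all roots of
unity whose order divides a power of $M$. It takes
$\vphi\Nm^{\ell/2}$ to $\vphi\theta^j\Nm^{\ell/2}$. Hence all the
$\vphi\theta^j$ have conductor $\fkf$, and the conductor of $\theta$
divides $\fkf$. These characters correspond to conjugate newforms of
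weight $\ell+1$. By Shimura's theorem \cite[Theorem~1]{S}, the
vanishing of a critical value of a newform is preserved by
conjugation, so that
\begin{equation}\label{E:shimura}
L(\tfrac12,\vphi)=0\quad\Longrightarrow\quad
L(\tfrac12,\vphi\theta^j)=0\ \text{ for all }j\geq0.
\end{equation}

Let $n$ and $m$ be the orders of $\theta_f$ on
$\prod_{p\in P}(1+M\calO_p)$ and on $\prod_{p\in P}(1+M\bbZ_p)$,
respectively. The exponential identifies $M\calO_p$ with
$1+M\calO_p$. We may therefore choose surjective $\bbZ_p$-linear forms
$\la_p\colon\calO_p\to\bbZ_p$ such that
\begin{equation}\label{E:lambda}
\theta_f(\exp Mx)=e^{2\pi i\la_p(x)/n_p}\quad(x\in\calO_p),
\qquad\text{and then}\qquad \gcd(\la_p(1),n_p)=n_p/m_p.
\end{equation}
One has $m_p=\max(1,q_p/M_p^2)$. Also $\fkf$ divides $M^2n$, and $n$
divides the order of $(\calO/\fkf)^\times$. Consequently
\begin{equation}\label{E:sizes}
m\mid n,\qquad m\mid q,\qquad q\ll m,\qquad \sqrt n\ll A\ll n.
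\end{equation}
Only finitely many $\vphi\in\fkX$ have a given $n$. It thus suffices
to prove nonvanishing when $n$ is large.

For a periodic function of $j\geq0$, we write $\Av_j$ for its mean
value.

\begin{lemma}\label{L:root}
There is a root of unity $\zeta$, depending on $\vphi$, such that
\[
W(\vphi\theta^j)=W(\vphi)\,\zeta^j\,u(j),
\qquad u(j)=\ep(1+Mj)^{1+Mj}.
\]
The function $u$ has period $q$. For every root of unity $\xi$, the
mean $\Av_j\xi^ju(j)$ is $O(q^{-1/2})$, and it vanishes unless
$\xi^q=1$.
\end{lemma}

\begin{proof}
For a place $v$ above $P$, let $\psi_v$ be the standard additive
character, and let $c_v$ generate the product of $\fkf_v$ and the
local different. Up to a factor depending only on $\ell$, the root
number $W(\vphi)$ is $\prod_v\vphi_v(c_v)g_v$, where
\[
g_v=(\Nm\fkf_v)^{-1/2}\sum_{x\in(\calO_v/\fkf_v)^\times}
\vphi_v(x)^{-1}\psi_v(x/c_v)
\]
if $v\mid\fkf$, and $g_v=1$ otherwise. If $v^2\nmid\fkf$, then
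$g_v\in\bbQ(\mu_M)$, so $\sigma_k(g_v)=g_v$. If $v^2\mid\fkf$, then
$g_v$ is a root of unity by the theorem of Lamprecht and Dwork
\cite[\S1]{T}. Its order divides a power of $M$, so
$\sigma_k(g_v)=g_v\cdot g_v^{Mj}$.

Passing from $\vphi$ to $\vphi\theta^j$ multiplies $\vphi_v(c_v)$ by
$\theta_v(c_v)^j$, and replaces $\vphi_v$ by $\vphi_v^k$ on units. The
substitution $x\mapsto kx$ shows that it replaces $g_v$ by
$\vphi_v(k)^{-k}\sigma_k(g_v)$. As $\prod_v\vphi_v(k)^{-1}=\ep(k)$,
the formula follows.

Since $\ep(k)^q=1$ for $k\equiv1\pmod M$, the function $u$ has period
$q$, and this gives the vanishing statement. Let $q_1$ be the least
positive integer with $q\mid q_1^2$, so that $q_1\ll\sqrt q$. Then
$e_0(y)=\ep(1+q_1y)$ is an additive character of order dividing $q_1$.
If $k^*$ is an inverse of $k$ modulo $q$, we have
$\ep(k+Mq_1t)=\ep(k)e_0(Mtk^*)$, and therefore
\[
u(j+q_1t)=u(j)\bigl(\ep(k)^{Mq_1}e_0(M)\bigr)^t.
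\]
Averaging first over $t$, we see that $|\Av_j\xi^ju(j)|$ is at most
the density of the $j$ for which
$\ep(1+Mj)^{Mq_1}=\xi^{-q_1}e_0(-M)$. The character $\ep^{Mq_1}$ of
$\prod_{p\in P}(1+M\bbZ_p)$ has order at least $m/q_1\gg\sqrt q$, so
this density is $O(q^{-1/2})$.
\end{proof}

\subsection{Level sets of characters}

The next lemma is the key point. What matters is that the exponent is
less than $1$, that $B$ may be as large as a power of $q$ beyond
$\sqrt q$, and that the constant does not depend on $\theta$.

\begin{lemma}\label{L:curved}
Let $1\leq B\leq q^{2/3}$ and $\xi\in\bbC$. The set $S$ of
$\alpha\in\calO$ prime to $P$ with $|\alpha|\leq B$ and
$\theta_f(\alpha)=\xi$ has $O(B^{11/12})$ elements.
\end{lemma}

\begin{proof}
We may assume that $q$ is large, since otherwise $B$ is bounded. We
may also replace $S$ by its intersection with one class modulo $M$.
The local factors of $\theta_f$ have coprime orders, so
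\eqref{E:lambda} gives
\begin{equation}\label{E:level}
\la_p\bigl(M^{-1}\log(\alpha/\alpha')\bigr)\equiv0\pmod{n_p}
\qquad(\alpha,\alpha'\in S,\ p\in P).
\end{equation}

We first cover $S$ by $O(B^{2/3})$ lines. Let $C$ be a large constant.
As $n\gg q\geq B^{3/2}$ and all prime factors of $n$ lie in $P$, there
is a positive integer $r$ with $r^2\mid n$ and $CB^2<r^3\ll B^2$. The
kernel of $\la_p$ on $\calO_p/r_p$ is cyclic of order $r_p$. Hence, by
\eqref{E:level}, the set $S$ meets at most $r$ classes modulo $Mr$.

Suppose that $\alpha_0,\alpha_1,\alpha_2\in S$ lie in one such class,
and write $\alpha_i=\alpha_0(1+Mrx_i)$ with $x_i\in\calO_p$. Since
$M^{-1}\log(1+Mrx_i)\equiv rx_i\pmod{r^2\calO_p}$, we get
$\la_p(x_i)\equiv0\pmod{r_p}$. Taking determinants in a $\bbZ$-basis
of $\calO$, it follows that $r_p\mid\det(x_1,x_2)$. So the integer
\[
\det(\alpha_1-\alpha_0,\alpha_2-\alpha_0)
=\Nm\alpha_0\cdot M^2r^2\det(x_1,x_2)
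\]
is divisible by $r^3$. It is also $O(B^2)$, so it is zero if $C$ was
chosen large enough. Thus the points of $S$ in each class are
collinear.

We now show that a line contains $O(1+B/\sqrt q)$ points of $S$. Write
these points as $\alpha_0+t\beta$, where $\alpha_0\in S$, the element
$\beta\in\calO$ is not divisible by any integer $>1$, and
$t\in M\bbZ$ satisfies $|t|\leq2B/|\beta|$. For $p\in P$ put
\[
\nu_p=\tfrac12\bigl(v_p(m)-v_p(\Nm\beta)\bigr).
\]
We claim that if $\nu_p>0$, then $t$ lies in at most two classes
modulo $p^{\lceil\nu_p\rceil}$.

Put $\gamma=\beta/\alpha_0\in\calO_p$ and
$f(t)=\la_p(\log(1+t\gamma))$, so that $f(t)\equiv0\pmod{n_p}$ at our
points. One computes
\[
f'(t)=\frac{a+bt}{\Nm(1+t\gamma)},\qquad
a=\la_p(\gamma),\quad b=\Nm\gamma\cdot\la_p(1).
\]
Since $m_p>1$, \eqref{E:lambda} gives $v_p(b)=v_p(n)-2\nu_p$. Expand
$\Nm(1+t\gamma)^{-1}=\sum_ic_it^i$, with $c_i\in\bbZ_p$ and $c_0=1$.
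Then
\[
f(t)=t\,u_1(t)\bigl(a+\tfrac12b\,h(t)\bigr),
\]
where
\[
u_1(t)=\sum_i\frac{c_it^i}{i+1},\qquad
u_2(t)=\sum_i\frac{2c_it^i}{i+2},\qquad
h(t)=t\,\frac{u_2(t)}{u_1(t)}.
\]
Because $p^2\mid M$, both $u_1$ and $u_2$ are restricted power series
in $t/M$ over $\bbZ_p$ that are congruent to $1$ modulo $p$. So $u_1$
takes unit values on $M\bbZ_p$, and $h$ is an isometry of $M\bbZ_p$.
At each of our points, either $v_p(t)\geq\nu_p$, or else
\[
v_p\bigl(a+\tfrac12b\,h(t)\bigr)\geq v_p(n)-\nu_p=v_p(b)+\nu_p.
\]
Two points $t,t'$ of the second kind satisfy
$v_p(t-t')=v_p(h(t)-h(t'))\geq\nu_p$. This proves the claim.

By the claim, $t$ lies in at most $2^{\#P}$ classes modulo an integer
that is at least $\prod_{p\in P}p^{\nu_p}\geq\sqrt m/|\beta|$. This
leaves $O(1+B/\sqrt m)$ values of $t$. Since $m\gg q\geq B^{3/2}$, we
conclude that $\#S\ll B^{2/3}(1+B/\sqrt q)\ll B^{11/12}$.
\end{proof}

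A power of $\theta_f$ that kills the rational numbers near $1$ has
flat level sets. Indeed, let $e$ be a multiple of $m$, and put
$d=n/\gcd(n,e)$. Then $\la_p(1)\equiv0\pmod{d_p}$, so the kernel of
$\la_p$ modulo $d_p$ is $\bbZ_p+d_p\calO_p$. Exponentiating, we find
that
\begin{equation}\label{E:flat}
\alpha\in1+M\calO_p,\quad\theta_f(\alpha)^e=1
\quad\Longrightarrow\quad\alpha\in\bbZ_p+d_p\calO_p.
\end{equation}

Call an integral ideal \emph{primitive} if it is prime to its
conjugate, and \emph{ambiguous} if it is equal to its conjugate. Every
integral ideal $\fka$ is uniquely the product of a primitive ideal
$\fka^\flat$ and an ambiguous ideal. We fix integral ideals $\fkc$
prime to $P$ that represent the ideal classes.

\begin{lemma}\label{L:flat}
Let $e$ and $d$ be as above. For $\xi\in\bbC$, $H\geq1$ and $Y>0$ one
has
\[
\sum_{\substack{(\fka,\fkf)=1,\ \theta(\fka)^e=\xi\\
\Nm\fka^\flat\geq H}}
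\frac{V(\Nm\fka/Y)}{\sqrt{\Nm\fka}}
\ll\frac{\log(2+Y)}{H^{1/4}}+\frac{\sqrt Y}d.
\]
\end{lemma}

\begin{proof}
Write $\fka=\alpha\fkb\fkc^{-1}$, where $\fkb$ is the part of $\fka$
above $P$ and $\alpha\in\fkc$ is prime to $P$. Fix $\fkb$, $\fkc$ and
the class of $\alpha$ modulo $M$. If $\alpha_0$ is one of the $\alpha$
that occur, then by \eqref{E:flat} all of them lie in the lattice
$(\bbZ\alpha_0+d\calO)\cap\fkc$, whose index in $\calO$ is at least
$d$. Let $\alpha_1$ be a shortest nonzero vector of this lattice.

The number of lattice points outside $\bbZ\alpha_1$ with
$|\alpha|\leq B$ is $O(B^2/d)$. By partial summation they contribute
$O((\Nm\fkb)^{-1/2}\sqrt Y/d)$.

The points of $\bbZ\alpha_1$ give the ideals $k\fka_1$, where
$k\geq1$ and $\fka_1=\alpha_1\fkb\fkc^{-1}$. These all have the same
primitive part. If any of them occurs in the sum, then
$\Nm\fka_1\geq\max(H,\Nm\fkb)$, and together they contribute
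$O((H\Nm\fkb)^{-1/4}\log(2+Y))$.

The lemma follows, because $\sum_\fkb(\Nm\fkb)^{-1/4}$ converges.
\end{proof}

\subsection{Characters far from the anticyclotomic direction}

We prove that $L(\frac12,\vphi)\neq0$ if $n$ is large and
$q\geq(\log n)^3$. Suppose that the value is zero.

Let $z\geq\max_{p\in P}p^2$ be a constant to be chosen. Let $\fkD$ be
the product of the prime ideals of norm at most $z$ that do not divide
$\fkf$, and put $X=q^{7/6}$. For each $\fkd\mid\fkD$, apply
\eqref{E:afe} to $\vphi\theta^j$ with $X/\Nm\fkd$ in place of $X$, and
multiply by $\mu(\fkd)(\vphi\theta^j)(\fkd)/\sqrt{\Nm\fkd}$, where
$\mu$ is the M\"obius function. Sum over $\fkd$ and average over $j$.
By \eqref{E:shimura} and Lemma~\ref{L:root} we obtain $S_1+S_2=0$,
where
\begin{align*}
S_1&=\sum_{(\fka,\fkf\fkD)=1,\ \theta(\fka)=1}
\frac{\vphi(\fka)}{\sqrt{\Nm\fka}}V\Bigl(\frac{\Nm\fka}X\Bigr),\\
S_2&=W(\vphi)\sum_{\fkd\mid\fkD}
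\frac{\mu(\fkd)\vphi(\fkd)}{\sqrt{\Nm\fkd}}
\sum_{(\fka,\fkf)=1}\frac{\ov{\vphi(\fka)}}{\sqrt{\Nm\fka}}
V\Bigl(\frac{X\Nm\fka}{A^2\Nm\fkd}\Bigr)
\Av_j\Bigl(\frac{\zeta\theta(\fkd)}{\theta(\fka)}\Bigr)^ju(j).
\end{align*}

The ideals in $S_1$ are prime to $P$, and apart from $\calO$ they have
norm greater than $z$. Write them as $\alpha\fkc^{-1}$, so that
$\theta_f(\alpha)=\theta(\fkc)$. By Lemma~\ref{L:curved}, for
$1\leq Y\leq q^{5/4}$ there are $O(Y^{11/24})$ of them with norm at
most $Y$. Those of norm greater than $q^{5/4}$ contribute $o(1)$ as
$n\to\infty$, by the decay of $V$. Summing dyadically gives
\[
S_1=1+O(z^{-1/24})+o(1),
\]
with an implied constant independent of $z$. Fix $z$ so that
$|S_1|\geq\frac12$ for all large $n$.

By Lemma~\ref{L:root}, the mean in $S_2$ is $O(q^{-1/2})$, and it
vanishes unless $\theta(\fka)^q=(\zeta\theta(\fkd))^q$. Apply
Lemma~\ref{L:flat} with $e=q$, $H=1$ and $Y=A^2\Nm\fkd/X$. Here
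$d\geq n/q$ and $A\ll n$, so
\[
S_2\ll_zq^{-1/2}\Bigl(\log n+\frac q{\sqrt X}\Bigr)
\ll(\log n)^{-1/2}+q^{-1/12}.
\]
This tends to zero, contradicting $S_1+S_2=0$.

\subsection{Characters near the anticyclotomic direction}

It remains to treat the case $q<(\log n)^3$. We assume that $n$ is
large and that $L(\frac12,\vphi)=0$, and we show that $\vphi$ is
self-dual.

Put $\rho=\theta^{2q}$ and $d=n/\gcd(n,2q)$, so that $d=n^{1-o(1)}$.
For $\fka$ prime to $P$ one has
$\theta(\fka\ov\fka)^q=\ep(\Nm\fka)^{Mq}=1$. Thus complex conjugation
inverts the Hecke character $\theta^q$. It follows that it inverts
$\rho$, and that $\rho$ is trivial on the ambiguous ideals prime to
$\fkf$.

\begin{lemma}\label{L:separate}
There is a constant $0<c<\frac14$ such that, for large $n$, the
character $\rho$ takes distinct values on the primitive ideals that
are prime to $\fkf$ and have norm less than $n^c$.
\end{lemma}

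\begin{proof}
Choose $p\in P$ with $d_p\geq d^{1/\#P}$, and let $\rho'$ be the
$p$-primary part of $\rho$. It is unramified outside $p$, and it is
ramified at some prime above $p$ because $d_p>1$. Since conjugation
inverts it, it is ramified at every prime above $p$. So all these
primes divide $\fkf$.

Suppose that $\rho(\fka_1)=\rho(\fka_2)$ for two ideals as in the
statement. Then $\fka_1\ov\fka_2$ is prime to $p$, and
$\rho'(\fka_1\ov\fka_2)=1$. Let $w$ be the class number times
$\#(\calO/M)^\times$. We may write $(\fka_1\ov\fka_2)^w=(\alpha)$ with
$\alpha\in1+M\calO_p$. As $\rho'$ is unramified outside $p$, the value
$\rho'((\alpha))$ is that of $\theta_f^{2q}$ on the image of $\alpha$
in $\calO_p^\times$. By \eqref{E:flat}, then,
$\alpha\equiv\ov\alpha\pmod{d_p}$.

On the other hand $|\alpha|\leq n^{cw}$. If $cw<1/\#P$ and $n$ is
large, this forces $\alpha=\ov\alpha$. Hence
$\fka_1\ov\fka_2=\ov\fka_1\fka_2$, and primitivity gives
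$\fka_1=\fka_2$.
\end{proof}

Consider the series $Z(s)=\sum_\fke\vphi(\fke)(\Nm\fke)^{-s}$ over the
ambiguous ideals. It agrees with the Dirichlet series $L(2s,\ep)$ up
to Euler factors at $P$, and these factors and their inverses are
bounded for $\Re s\geq\frac14$. Put $Z=Z(\frac12)$. Since $\ep$ is
nontrivial, the classical lower bound for $|L(1,\ep)|$ gives
\begin{equation}\label{E:Z}
|Z|\gg q^{-1}=n^{-o(1)}.
\end{equation}
Move the contour in the integral for $V$ to $\Re s=-\frac14$, and use
the bound $L(\frac12+it,\ep)\ll q(1+|t|)$. This yields
\begin{equation}\label{E:ambiguous}
\sum_\fke\frac{\vphi(\fke)}{\sqrt{\Nm\fke}}
V\Bigl(\frac{\Nm\fke}Y\Bigr)=Z+O(qY^{-1/4}).
\end{equation}

For a root of unity $x$, put
\[
T(x)=\sum_{(\fka,\fkf)=1,\ \rho(\fka)=x}
\frac{\vphi(\fka)}{\sqrt{\Nm\fka}}V\Bigl(\frac{\Nm\fka}A\Bigr).
\]
By Lemma~\ref{L:flat}, the terms with $\Nm\fka^\flat\geq n^c$
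contribute $O(n^{-c/4}\log n+\sqrt n/d)$. Since
$\rho(\fka)=\rho(\fka^\flat)$, Lemma~\ref{L:separate} shows that the
remaining terms, if there are any, have a common primitive part
$\fka_0$. We evaluate their sum by \eqref{E:ambiguous}, with
$Y=A/\Nm\fka_0\gg n^{1/4}$. Thus, for a constant $\delta>0$,
\begin{equation}\label{E:T}
T(x)=\frac{\vphi(\fka_0)}{\sqrt{\Nm\fka_0}}\,Z+O(n^{-\delta})
\end{equation}
if $x=\rho(\fka_0)$ for a primitive $\fka_0$ prime to $\fkf$ of norm
less than $n^c$. For all other $x$ we have $T(x)=O(n^{-\delta})$.

Write $W=W(\vphi)$ and $\xi=\zeta^{2q}$. Lemma~\ref{L:root} gives
$W(\vphi\rho^j)=W\xi^j$. So \eqref{E:afe} with $X=A$, together with
\eqref{E:shimura}, says that
\[
\sum_xT(x)x^j+W\sum_x\ov{T(x)}\,(\xi/x)^j=0\qquad(j\geq0).
\]
These are finite sums, and the functions $j\mapsto x^j$ are linearly
independent. Therefore
\begin{equation}\label{E:reflect}
T(x)+W\,\ov{T(\xi/x)}=0\qquad\text{for every root of unity }x.
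\end{equation}

First take $x=1$. Then $|T(\xi)|=|Z|+O(n^{-\delta})$. In view of
\eqref{E:Z} and \eqref{E:T}, this is possible only if
$\xi=\rho(\fka_0)$ with $\Nm\fka_0=1$. Hence
\begin{equation}\label{E:sign}
\xi=1\qquad\text{and}\qquad Z+W\ov Z=O(n^{-\delta}).
\end{equation}

Now suppose that $\vphi$ is not self-dual. Then $\ep$ is neither
trivial nor $\eta$, so it is nontrivial on the kernel of $\eta$. By
Linnik's theorem \cite[Chapter~18]{IK}, there is a split prime $\fkq$
of $K$, not above $P$, with
\[
\ep(\Nm\fkq)\neq1\qquad\text{and}\qquad\Nm\fkq\ll q^{O(1)}=n^{o(1)}.
\]
Take $x=\rho(\fkq)$ in \eqref{E:reflect}, so that
$\xi/x=\rho(\ov\fkq)$. By \eqref{E:T},
\[
\vphi(\fkq)Z+W\,\ov{\vphi(\ov\fkq)}\,\ov Z=O(n^{-\delta+o(1)}).
\]
Substitute \eqref{E:sign}, divide by $Z$, and multiply by
$\vphi(\ov\fkq)$. By \eqref{E:norm} and \eqref{E:Z} the result is
\[
\ep(\Nm\fkq)-1=O(n^{-\delta+o(1)}).
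\]
But $\ep(\Nm\fkq)$ is a root of unity different from $1$ of order at
most $q$, so its distance from $1$ is at least $1/q>(\log n)^{-3}$.
For large $n$ this is a contradiction, and Theorem~\ref{T:main} is
proved. \qed

\begin{remark}
The method does not reach the rest of Mazur's conjecture. If $E$ does
not have CM by $K$, then the twisted $L$-function $L(E/K,\chi,s)$ in
general has degree four and does not factor as above. The sums in its
approximate functional equation then have length about $n^2$ rather
than $n$, which lies outside the range of Lemma~\ref{L:curved}.
\end{remark}

\end{document}
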